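# The multiplication table problem in every dimension: asymptotics and oscillation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula for the number of distinct entries in the $k$-fold multiplication table, for every $k\ge2$, when the sides have comparable logarithmic size. One proof covers polynomials over a finite field, permutations and integers. The formula contains a periodic factor. For $k=2$ we prove that this factor is non-constant for a non-empty open set of shapes, for polynomials, for permutations and for Ford's function $H(x,y,2y)$. For these shapes no asymptotic formula with a constant leading coefficient exists.

## 1. Introduction

Fix $k\ge2$ and put
$$d=k-1,\quad \theta=\frac d{\log k},\quad \delta=\theta\log\theta-\theta+1,\quad c=\frac{\log\theta}{\log k}\in(0,1),\quad s_r=c+\frac{2\pi i r}{\log k}\quad(r\in\mathbb Z).$$
For $\mathbf b=(b_1,\dots,b_k)$ with sum $n$, let $P(\mathbf b)$ be one of the following proportions.

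* **(F)** $q^{-n}\#\{F_1\cdots F_k: F_h\in\mathbb F_q[t]\text{ monic of degree }b_h\}$, with $q$ fixed.
* **(S)** The proportion of permutations in $S_n$ having disjoint invariant sets of sizes $b_1,\dots,b_k$.
* **(Z)** $e^{-n}\#\{m_1\cdots m_k: m_h\in\mathbb N,\ m_h\le e^{b_h}\}$.
* **(H)** For $k=2$, the ratio $H(x,y,2y)/x$ with $x=e^n$ and $y=e^{b_1}$. Here $H(x,y,2y)$ counts the integers up to $x$ with a divisor in $(y,2y]$.

### Previous results

When all $b_h\asymp n$, the order of magnitude $P(\mathbf b)\asymp n^{-\delta}(\log n)^{-3/2}$ is known in the following cases. For $k=2$ it is due to Ford [F] in (Z) and (H), to Eberhard, Ford and Green [EFG] in (S), and to Meisner [M] in (F). For $k\ge3$ it is due to Koukoulopoulos [K1, K2] in (Z), and to Eberhard, Ford and Koukoulopoulos [EFK] in (S).

Green and Sawhney [GS] recently treated the limit $p(b)=\lim_{n\to\infty}P(b,n-b)$ in (S). They proved that $p(b)\sim f(\log_2b)\,b^{-\delta}(\log b)^{-3/2}$ for a $1$-periodic function $f$, and conjectured that $f$ is not constant. They also announced an asymptotic for the $N\times N$ table of integers, and I claim no priority for that case. Oscillation had been suggested in [BPPW]. To my knowledge it has not been proved in any of these problems.

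### New results

Call a sequence of vectors $\mathbf b$ *admissible of shape* $\boldsymbol\alpha$ if:

* $n\to\infty$ and $\mathbf b/n\to\boldsymbol\alpha$, with all $\alpha_h>0$;
* for each pair $h,h'$, either $b_h=b_{h'}$ throughout or $|b_h-b_{h'}|\to\infty$.

Let $\Pi\le S_k$ be the eventual stabilizer of $\mathbf b$, and put $g=|\Pi|$. In (H) we require $g=1$.

**Theorem 1.** *In each of the four problems there is a positive function $f_{\boldsymbol\alpha}(t)$, continuous in $(\boldsymbol\alpha,t)$ and real-analytic and $1$-periodic in $t$, such that along every admissible sequence*
$$P(\mathbf b)=\frac{g^{-c}f_{\boldsymbol\alpha}(\theta\log n+\log_k g)+o(1)}{n^{\delta}(\log n)^{3/2}}.$$
*It has the form*
$$f_{\boldsymbol\alpha}(t)=-C\sum_{r\in\mathbb Z}\Gamma(-s_r)\,A_r(\boldsymbol\alpha)\,B_r\,e^{-2\pi i rt}.\tag{1.1}$$
*The numbers $A_r(\boldsymbol\alpha)$ are the same in all four problems, while $C>0$ and $B_r$ do not depend on the shape. They are defined in Section 2.*

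For $k=2$ write $f_\alpha$ and $A_r(\alpha)$ when $\boldsymbol\alpha=(\alpha,1-\alpha)$.

**Theorem 2.** *Let $k=2$. In problem (F) for every $q$, and in problems (S) and (H), the set of $\alpha\in(0,\frac12)$ for which $f_\alpha$ is non-constant is open and contains arbitrarily small numbers. For such $\alpha$, the sequence*
$$n^\delta(\log n)^{3/2}\,P(\lfloor\alpha n\rfloor,\,n-\lfloor\alpha n\rfloor)$$
*does not converge.*

**Corollary 3.**

*(a) In (F) and (S), $P(b,b)\sim(\log2)\,P(b-j,b+j)$ whenever $j\to\infty$ and $j=o(b)$.*

*(b) In (F) and (S) with $k=2$, the functions $2^{-j\delta}f_{2^{-j}}$ converge uniformly to a positive function $f_0$. If $b\to\infty$ and $n/b\to\infty$, then $P(b,n-b)\sim f_0(\log_2b)\,b^{-\delta}(\log b)^{-3/2}$.*

*(c) Let $n\to\infty$ with least prime factor $k\in\{2,3\}$. The proportion of elements of $S_n$ lying in a transitive subgroup other than $S_n$ or $A_n$ is asymptotic to $P(n/k,\dots,n/k)$ in (S), and so is given by Theorem 1.*

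Part (b) contains the asymptotic formula of [GS]. I do not decide whether $f_0$ or $f_{1/2}$ is constant, so the conjecture of [GS] remains open in its original form. Theorem 2 does not cover (Z).

The random walk barrier used below is Ford's idea. The form of the answer, with one statistic $\varrho$ for the large parts and one statistic $\tau$ for the small parts, comes from [GS]. Our Poisson approximation is a moment argument. Unrestricted moments are too large when $k$ is large [K1], so we count only balanced colourings. We organize the count by flags of subspaces, in the spirit of [FGK]. No result of [GS] is used.

## 2. A common model

### 2.1 Parts and colourings

Let $\mathbb G$ be $\mathbb Z$ or $\mathbb R$, with counting or Lebesgue measure, written $|\cdot|$ or $dw$. Let $\nu$ be a measure on $\mathbb G\cap[\frac12,\infty)$, finitely supported in each bounded interval. Assume that, as $x\to\infty$,
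$$\nu((0,x])=\log(x/C_0)+o(1),\qquad x\,\nu(x+I)\to|I|\tag{2.1}$$
for some $C_0>0$ and every bounded interval $I$ of $\mathbb G$. In particular $\nu([x,x+1])\ll1/x$.

Given *parts* $a_1,\dots,a_N$ and a *colouring* $\chi:\{1,\dots,N\}\to\{1,\dots,k\}$, put
$$T=\sum_i a_i,\qquad\sigma(\chi)=\sum_i a_ie_{\chi(i)}\in\mathbb G^k,$$
where $e_1,\dots,e_k$ is the standard basis. A bar over a vector deletes its last coordinate.

A *window* $E$ is a finite subset of $\mathbb Z^k$, or a finite union of bounded convex polytopes in $\mathbb R^k$, possibly with faces omitted. Its slices are $E_w=\{\bar{\mathbf y}:\mathbf y\in E,\ \sum y_h=w\}$. A *solution* is a colouring with $\sigma(\chi)\in\mathbf b+E$. Let $\mathcal H$ be the event that a solution exists, and define
$$\mathcal M(\mathbf b,E)=\sum_{N\ge0}\frac1{N!}\int e^{T-n}\,1_{\mathcal H}\,d\nu^N .$$

Put $\lambda=e^{1/\theta}=k^{1/d}$ and $a(u)=\inf\{x:\theta\nu((0,x])\ge u\}$. Then $a(u)\sim C_0\lambda^u$. The map $a$ sends a rate-one Poisson process to a Poisson process of intensity $\theta\nu$.

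### 2.2 The limiting objects

Consider the random walk with steps $\mathrm{Poisson}(1)-1$. For integers $x,y\ge1$, let $\mathsf K_j(x,y)$ be the probability that it goes from $x$ to $y$ in $j$ steps while staying positive. We use the standard estimates
$$\mathsf K_j(x,y)\ll xy\,(j+1)^{-3/2},\qquad j^{3/2}\mathsf K_j(x,y)\to xV(y)\quad(j\to\infty);\tag{2.2}$$
see [CC, DW]. Here $V>0$ is a multiple of a renewal function. It has bounded increments and is harmonic for the reversed walk killed on leaving the positive integers.

For a rate-one Poisson process on $(0,\infty)$, let $U(u)$ be the number of points in $(0,u]$ minus $u$. Define finite measures $Q^{+,x}$ and $Q^{-,y}$ on point configurations by the martingale densities
$$(x+U(u))\,1\{x+U>0\text{ on }[0,u]\},\qquad V(y-U(j))\,1\{y-U(i)>0\text{ for }i=0,\dots,j\}.$$

If $x<x'$, then $Q^{+,x}$ is the restriction of $Q^{+,x'}$ to the event that $x+U>0$ forever. Indeed, on survival up to time $u$ the two densities differ by a bounded amount, and the survival probability tends to zero. The same holds for $Q^{-,y}$. Let $Q^+$ and $Q^-$ be the increasing limits; they are $\sigma$-finite. The Markov property gives:

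**(R)** *Under $Q^\pm$, the points in $(0,u]$ form an ordinary Poisson process, and the later points form an independent shifted copy of $Q^\pm$. Here $u$ is real for $Q^+$ and an integer for $Q^-$.*

In particular, Mecke's formula holds for $Q^+$. The *profile* of a configuration is its sequence of counts in the cells $(j-1,j]$. The path $U$ can reach a negative integer only at an integer time, so for integer $x$ and $u$ the densities above depend only on the profile. Given the profile, the points are therefore independent and uniform in their cells. We list them cell by cell, in random order within a cell.

The *upper configuration* $\mathbf x=(x_i)$ consists of the numbers $\lambda^{-u}$, where $u$ runs over the points of $Q^+$. Its sum $T$ is finite almost everywhere. The *lower configuration* $\mathbf z=(z_i)$ consists of the numbers $a(u)$, where $u$ runs over the points of $Q^-$.

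For $0<t\le1$ define
$$Q_t[F]=Q^+\Big[\frac{\theta}{t-T}\,F(\mathbf x\cup\{t-T\})\,;\ t-T>\max\mathbf x\Big].$$
Equivalently, $Q_t$ is the $Q^+$-integral, over profiles, of measures $P_t$. To obtain $P_t$, take the law of $\mathbf x$ given the profile, set $x_1=t-\sum_{i\ge2}x_i$, and weight by the density of $x_1$. Both descriptions restrict the joint density of the first non-empty cell to the hyperplane $T=t$. Writing $\mathrm{dil}_t$ for dilation by $t$, Mecke's formula and (R) give
$$Q^+|_{T\le1}=\int_0^1Q_t\,dt,\qquad Q_t=t^{\theta-1}\,\mathrm{dil}_tQ_1.\tag{2.3}$$

Let $\mu_{\mathbf x}$ be the law of $\bar\sigma(\chi)$ for a uniformly random colouring of $\mathbf x$. Fix a Lipschitz, compactly supported probability density $\kappa$ on $\mathbb R^d$, and put $\kappa_\eta=\eta^{-d}\kappa(\cdot/\eta)$. Define
$$\varrho_\eta(\mathbf x,\boldsymbol\alpha)=\int\kappa_\eta(\mathbf y-\bar{\boldsymbol\alpha})\,d\mu_{\mathbf x}(\mathbf y).$$
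We shall show that, as $\eta\to0$, this converges locally in $Q_1$-measure to a limit $\varrho(\mathbf x,\boldsymbol\alpha)$. For the lower configuration put
$$\tau_E(w)=\lim_{K\to\infty}k^{-K}\big|E_w-\{\bar\sigma(\chi):\chi\text{ a colouring of }z_1,\dots,z_K\}\big| .$$
This limit exists because the sequence is non-increasing. Finally, with $0^{s_r}=0$, set
$$A_r(\boldsymbol\alpha)=Q_1[\varrho(\mathbf x,\boldsymbol\alpha)^{s_r}],\qquad B_r(E)=\int_{\mathbb G}e^w\,Q^-[\tau_E(w)^{s_r}]\,dw,\qquad C=\frac{C_0^{-\theta}}{\theta^{3/2}\log k}.$$

**Proposition 4.** *Fix a window $E$.*

*(a) If all $b_h\ge\varepsilon n$ and $n$ is large, then $\mathcal M(\mathbf b,E)\ll_{\varepsilon,E}n^{-\delta}(\log n)^{-3/2}$.*

*(b) If $E$ is $\Pi$-invariant, then $\mathcal M(\mathbf b,E)$ satisfies the asymptotic formula of Theorem 1, with $B_r(E)$ in place of $B_r$ in (1.1). Moreover $0<A_0(\boldsymbol\alpha)<\infty$ and $B_0(E)<\infty$, and $B_0(E)>0$ if $|E|>0$.*

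### 2.3 Deduction of Theorem 1

In (S), take $\nu(\{j\})=1/j$ and $E=\{0\}$. Then $P=\mathcal M$ by Cauchy's formula.

In the other cases write $\|u\|$ for $\log u$ or $\deg u$, and $\mathrm Nu$ for $u$ or $q^{\deg u}$. Give $\nu$ mass $1/\mathrm Np$ at $\|p\|$ for each prime $p$. Then (2.1) follows from Mertens' theorem and the prime number theorem, or from the prime polynomial theorem.

Write $(1-z)^{-1}=e^z\sum_j h_jz^j$, so that $h_0=1$, $h_1=0$ and $0\le h_j\le1$. This expresses the constant function $1$ as the Dirichlet convolution of the multiplicative functions $p^j\mapsto1/j!$ and $h:p^j\mapsto h_j$. The function $h$ is supported on squarefull elements.

Let $\Omega$ be $\{0\}$ in (F), $(-\infty,0]^k$ in (Z), and $\{0<y_1\le\log2,\ y_1+y_2\le0\}$ in (H). Put
$$E^{(u)}=\bigcup_{u_1\cdots u_k=u}\big(\Omega-(\|u_1\|,\dots,\|u_k\|)\big).$$
The convolution identity gives exactly
$$P(\mathbf b)=\sum_u\frac{h(u)e^{\|u\|}}{\mathrm Nu}\,\mathcal M(\mathbf b,E^{(u)}).$$

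Cut $\Omega$ into slabs on which the coordinate sum lies in $(-j-1,-j]$. Both $\mathcal M$ and $B_r$ are additive over slabs. Terms with $\|u\|>\sqrt n$ or $j>\sqrt n$ trivially contribute $O(e^{-\sqrt n/10})$ in total. For any other term, cover the window by unit cubes and apply Proposition 4(a). The term is
$$\ll \frac{h(u)d_k(u)}{\mathrm Nu}(1+j)^ke^{-j}\,n^{-\delta}(\log n)^{-3/2},$$
where $d_k$ is the $k$-fold divisor function. This is summable over $u$ and $j$. Dominated convergence gives the asymptotic formula, with
$$B_r=\sum_u\frac{h(u)e^{\|u\|}}{\mathrm Nu}B_r(E^{(u)}).\tag{2.4}$$

Since $|A_rB_r|\le A_0B_0$ and $\Gamma(-s_r)$ decays exponentially, $f_{\boldsymbol\alpha}$ is analytic. Section 5 shows that $f_{\boldsymbol\alpha}\asymp A_0B_0>0$. Joint continuity follows by a diagonal argument, because the formula holds along every admissible sequence with $g=1$. ∎

## 3. Reduction to good profiles

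Let $L$ be the least integer with $X:=C_0\lambda^L\ge n$. Take a rate-one Poisson process on $(0,L]$ and map its $N$ points to parts by $a$. For large $n$, every part occurring in a solution is smaller than $a(L)$. Hence, with $D=N-L$,
$$\mathcal M(\mathbf b,E)=(e/\theta)^L\,\mathbb E[\theta^{-D}e^{T-n}1_{\mathcal H}].\tag{3.1}$$

Number the unit cells **from the top**, and let $N_1,\dots,N_L$ be their counts. List the parts $a_1,\dots,a_N$ in the same direction. If $a_i$ lies in cell $j(i)$, put $\ell_i=X\lambda^{-j(i)}$. Given the profile, the parts are independent, $a_i\asymp\ell_i$, and
$$\mathbb P(a_i\in I)\ll(1+|I|)/\ell_i\quad\text{for every interval }I.\tag{3.2}$$

Put
$$U_j=\sum_{i\le j}(N_i-1),\qquad\langle j\rangle=1+\min(j,L-j),\qquad Y=\max\Big(1,\ \max_j N_j\langle j\rangle^{-1/(10k)}\Big).$$
Thus $U_L=D$. Call the profile *$m$-good* if
$$|D|\le m,\qquad Y\le m,\qquad \langle j\rangle^{1/7}-m\le U_j\le\tfrac12\langle j\rangle+m\quad(0\le j\le L).$$

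**Lemma 5.** *If all $b_h\ge\varepsilon n$, then $XL^{3/2}\,\mathbb E[\theta^{-D}1_{\mathcal H}]\ll1$. The contribution of profiles that are not $m$-good tends to zero as $m\to\infty$, uniformly for large $n$.*

*Proof.* Let $j_0$ be the first index in $[0,L]$ at which $U$ is minimal. We first show that
$$X\,\mathbb P(\mathcal H\mid\text{profile})\ll Y^{3k}\langle j_0\rangle^{1/10}k^{U_{j_0}}.\tag{3.3}$$

The parts below the top $j$ cells sum to $O(Xt_j)$, where $t_j=Y\langle j\rangle^{1/(10k)}\lambda^{-j}\ll Y\lambda^{-j/2}$. So in any solution the first part of each colour has $\ell_i\gg X/Y^2$.

Suppose $t_{j_0}$ exceeds a small constant. Applying (3.2) to $a_1$ and the condition $T=n+O(1)$ bounds the left side of (3.3) by $O(Y^2)=O(Y^2t_{j_0}^d)$. This suffices, because $U_{j_0}\ge-j_0$.

Otherwise every colour must occur in the top $j_0$ cells. Fix one of the $k^{j_0+U_{j_0}}$ colourings of those cells, and condition on all parts except the first of each colour. Then $d$ of these $k$ parts are confined to intervals of length $O(Xt_{j_0})$. The condition on $T$ confines the last one to an interval of length $O(1)$. Now (3.2) gives (3.3).

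Put $x=1-U_{j_0}$ and $y=x+D$; both are positive integers. Then $\theta^{-D}k^{U_{j_0}}=k^{1-(1-c)x-cy}$. Consider the measure
$$\mathbb W=L^{3/2}k^{-(1-c)x-cy}\,\mathbb P .$$
The probability of given values $x,y,j_0$ is at most
$$\mathsf K_{j_0}(x,1)\,\mathsf K_{L-j_0}(1,y)\ll xy\,\langle j_0\rangle^{-3/2}L^{-3/2}.$$
Thus $\mathbb W[\langle j_0\rangle^{1/3}]\ll1$, and $x$ and $y$ are tight under $\mathbb W$.

Adding a point changes each of $x,y$ by at most one. The Poisson identity $\mathbb E[(N_j)_pF(N_j)]=\mathbb E F(N_j+p)$, where $(\cdot)_p$ is the falling factorial, therefore gives $\mathbb W[N_j^p]\ll_p1$. Summing over $j$ with $p$ large shows that $Y$ has bounded moments of every order. By (3.3) and Hölder's inequality, any set $\mathcal B$ of profiles contributes $O(\mathbb W(\mathcal B)^{1/2})$.

It remains to treat the inequalities for $U_j$, and we may fix $x$ and $y$. The probability that also $x+U_j=z$ is at most
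$$\mathsf K_j(x,z)\,\mathsf K_{L-j}(z,y)\ll_{x,y}L^{-3/2}z^2\langle j\rangle^{-3/2}.$$
The series $\sum_j\langle j\rangle^{3/7-3/2}$ converges, so failure of the lower inequality has $\mathbb W$-measure tending to zero as $m\to\infty$. If $z>\langle j\rangle/2$, Chernoff's bound for the shorter piece of the walk improves the estimate to $O_{x,y}(L^{-3/2}ze^{-c'z})$ for some $c'>0$. This handles the upper inequality. ∎

Lemma 5 and (3.1) prove Proposition 4(a).

## 4. The Poisson limit

Fix $m$, $D$ and a $\Pi$-invariant window $E$. Take an admissible sequence with $n/X\to t$, and for each member an $m$-good profile with $N-L=D$. Assume that the profiles *converge at both ends*: for each fixed $j$, both $N_j$ and $N_{L+1-j}$ are eventually constant. In this section all probabilities are conditional on the profile. The measure $P_t$ and the law of $\mathbf z$ refer to the two limiting profiles.

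Put $w=T-n$. Let $I$ be a bounded interval of positive measure containing the coordinate sums of all points of $E$. Write
$$\mathcal E[F]=X\,\mathbb E[e^w1_{w\in I}F],\qquad C_1=\frac{k^N}{gX^d}=\frac{k^D}{gC_0^d}.$$
Let $\mathcal E_\infty$ denote integration against $e^w1_I\,dw\otimes P_t\otimes\mathrm{law}(\mathbf z)$.

**Proposition 6.** *As $\eta\to0$, the function $\varrho_\eta(\mathbf x,t\boldsymbol\alpha)$ converges in $L^1(P_t)$ to a limit $\varrho$. Moreover,*
$$\mathcal E[1_{\mathcal H}]\longrightarrow\mathcal E_\infty\big[1-\exp(-C_1\tau_E(w)\varrho)\big].$$
*The right side is positive if $|E|>0$ and $\int\varrho\,dP_t>0$.*

We write $o_K(1)$ for a quantity whose limit superior in absolute value, as $n\to\infty$, tends to zero as $K\to\infty$.

Put $[i]=\min(i,N+1-i)$. We have $i-j(i)\ge U_{j(i)-1}$, and goodness gives $[i]\ll\langle j(i)\rangle^{21/20}$. Hence
$$\lambda^{N-i}/\ell_i\ll\exp(-[i]^{1/8}).\tag{4.1}$$
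Goodness also shows that the first $K$ parts are $\gg_KX$, that the last $K$ parts are $O_K(1)$, and that $\sum_{i>K}a_i=o_K(1)X$. So there is a constant $K_0$ such that any colouring whose colour sums all exceed $\frac12\min b_h$ uses every colour on $[1,K_0]$.

### Step 1. Counting tuples of balanced colourings

Cut $[1,N]$ into consecutive blocks. The $u$-th block from either end has length $\lceil u^{1/10}\rceil$, and any remainder is merged into a central block. Fix a small $\varepsilon_0=\varepsilon_0(k)>0$ and a large integer $R$.

Call a colouring *balanced* if every colour has frequency within $\varepsilon_0$ of $1/k$ in every block, except possibly the first $R$ blocks from each end. By Chernoff's bound, the proportion of unbalanced colourings is $o_R(1)$. Until the end of Step 4, $R$ is fixed. Let $\mathcal C$ be the set of balanced colourings that use every colour on $[1,K_0]$.

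For a tuple $\boldsymbol\chi=(\chi^1,\dots,\chi^p)$ put
$$v_i=(e_{\chi^1(i)},\dots,e_{\chi^p(i)})\in\mathbb R^{kp},\qquad V_i=\mathrm{span}(v_1,\dots,v_i).$$
Call $i$ a *pivot* if $V_i\ne V_{i-1}$, and put $\omega(\boldsymbol\chi)=X\prod_{i\text{ pivot}}\ell_i^{-1}$. Conditioning on the non-pivots and using (3.2) gives, uniformly in the targets $\mathbf y^j$,
$$X\,\mathbb P\big(\sigma(\chi^j)=\mathbf y^j+O(1)\text{ for all }j\le p\big)\ll_p\omega(\boldsymbol\chi).\tag{4.2}$$

Call $\boldsymbol\chi$ *$K$-rich* if each of the $k^p$ colour patterns occurs at least twice on $[1,K]$. Call it *$K$-degenerate* if $\chi^j=\pi\circ\chi^{j'}$ on $[1,N-K]$ for some $j\ne j'$ and some $\pi\in S_k$. Both properties persist when $K$ increases.

**Lemma 7.** *For each $p\ge1$ we have $\sum_{\boldsymbol\chi\in\mathcal C^p}\omega(\boldsymbol\chi)\ll_p1$. Tuples that are neither $K$-rich nor $K$-degenerate contribute $o_K(1)$.*

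*Proof.* For $p=1$, both claims follow from $\omega\ll X^{-d}\asymp k^{-N}$.

For $p\ge2$, fix $\chi^1,\dots,\chi^{p-1}$. Their pivots remain pivots when $\chi^p$ is added. Put
$$W_i=\{u\in\mathbb R^k:(0,\dots,0,u)\in V_i\}.$$
These spaces increase with $i$ and lie in the hyperplane of coordinate sum zero. Their dimension rises, by one, exactly at the new pivots $i_1<\dots<i_e$. So $e\le d$.

Fix the new pivots, and fix the values of $\chi^p$ at all pivots; there are $O_p(1)$ choices for these values. This determines every $V_i$. It confines $\chi^p(i)$ to one class $\mathcal K_i$ of the equivalence relation $e_h-e_{h'}\in W_i$ on the colours. So there are at most $\prod_i|\mathcal K_i|$ choices for $\chi^p$. If any choice is balanced, we may use it to estimate this product.

Consider a block on which balance is required and which contains no new pivot. Let $\dim W_i=u$ there. The average of $\log|\mathcal K_i|$ over the block is $0$ if $u=0$, and at most $\log k$ if $u=d$. If $0<u<d$, it is at most
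$$\sum_{\text{classes }\mathcal K}\frac{|\mathcal K|}k\log|\mathcal K|+O_k(\varepsilon_0)\le\frac ud\log k-\varepsilon_1$$
for some $\varepsilon_1(k)>0$, provided $\varepsilon_0$ is small. Indeed, $\sum_{\mathcal K}(|\mathcal K|-1)\le u$, every class has size less than $k$, and $x\log x/(x-1)$ is strictly increasing.

The remaining blocks have total length $O(1+\sum_l[i_l]^{1/10})$. Also $\sum_i\dim W_i=\sum_l(N+1-i_l)$. By (4.1), the number of choices for $\chi^p$, multiplied by $\prod_l\ell_{i_l}^{-1}$, is therefore
$$\ll\exp\big(-\varepsilon_1\#\{i:0<\dim W_i<d\}\big)\prod_{l\le e}\exp\big(-\tfrac12[i_l]^{1/8}\big).\tag{4.3}$$
The sum of (4.3) over all choices of new pivots is bounded. This proves the first claim by induction.

For the second claim, induction lets us assume that the first $p-1$ colourings form a $K$-rich tuple. By (4.3), at a cost of $o_K(1)$ we may also assume that all $[i_l]\le K$ and that $\dim W_K\in\{0,d\}$.

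Suppose $W_K=0$. Then $W_{N-K}=0$. So there are maps $u_j:\{1,\dots,k\}\to\mathbb R^k$ with
$$e_{\chi^p(i)}=\sum_{j<p}u_j(\chi^j(i))\qquad(i\le N-K).$$
By richness, every sum $\sum_ju_j(h_j)$ is a standard basis vector. If two of the maps $u_j$ were non-constant, we would obtain $e_{h_1}+e_{h_4}=e_{h_2}+e_{h_3}$ with $h_1\notin\{h_2,h_3\}$, which is impossible. So $\chi^p=\pi\circ\chi^j$ on $[1,N-K]$ for some $j$ and some map $\pi$. This map is a bijection, since $\chi^p$ uses every colour there. The tuple is $K$-degenerate.

Suppose instead that $\dim W_K=d$. Then there are $1+pd$ pivots, all in $[1,K]$, so $\omega\ll_Kk^{-pN}$. Those tuples of this kind that are not $K'$-rich contribute $O_K(1)\,o_{K'}(1)$. Let $K'\to\infty$ and then $K\to\infty$. ∎

### Step 2. A local limit theorem

Let $\psi:\ell^1\to[0,1]$ be Lipschitz; we evaluate it at $(a_i/X)_i$. Fix a $K$-rich $p$-tuple and condition on the parts $a_i$ with $i>K$. Let $M\mathbf a$ be the contribution of $\mathbf a=(a_1,\dots,a_K)$ to
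$$(T,\bar\sigma(\chi^1),\dots,\bar\sigma(\chi^p))\in\mathbb G^{1+pd}.$$
The limiting variables $x_1,\dots,x_K$ have density $\theta/x$ on their cells. Let $J$ be the density of $M(x_1,\dots,x_K)$, weighted by $\psi$. We claim that for each compactly supported Riemann integrable function $\phi$,
$$X^{1+pd}\,\mathbb E\big[\psi\,\phi(M\mathbf a-\mathbf y)\,\big|\,a_i,\ i>K\big]=J(\mathbf y/X)\int\phi+o(1),\tag{4.4}$$
uniformly in $\mathbf y\in\mathbb G^{1+pd}$ and in the conditioning. We also claim that, for fixed $K$, the functions $J$ are uniformly bounded and equicontinuous.

Take one column of $M$ with pattern $(k,\dots,k)$, and one for each pattern differing from it in exactly one place. These $1+pd$ columns form a unimodular matrix. Condition on the other variables and solve for these ones. By (2.1), $X$ times the law of each of them is asymptotically Haar measure multiplied by its limiting density, on bounded intervals away from the endpoints of its cell. Averaging over the other variables gives (4.4).

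The endpoints cause no difficulty, because each chosen column occurs a second time. Integrating over the second variable shows that a solved variable lies within $\eta X$ of an endpoint with probability $O_K(\eta)+o(1)$. The same observation gives equicontinuity, since the densities are bounded and Lipschitz inside their cells.

The case $p=0$ shows that, under $\mathcal E$, the joint law of $w$, of $(a_i/X)_i$ and of any fixed number of bottom parts converges weakly to the corresponding law under $\mathcal E_\infty$.

### Step 3. Factorial moments

Let $K$ be a block boundary. Let $Z_K$ be the number of $\Pi$-orbits of colourings of $[1,N-K]$ that extend to a balanced solution. The action on these colourings is free. Also $Z_K>0$ exactly when a balanced solution exists.

A balanced colouring $\chi$ of $[1,N-K]$ extends exactly when $\bar\sigma(\chi)\in\bar{\mathbf b}+F_w$, where
$$F_w=E_w-\{\bar\sigma(\chi'):\chi'\text{ a balanced colouring of the last }K\text{ parts}\}.$$
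Put
$$\tau_K^*(w)=k^{-N}|F_w|\cdot\#\{\text{balanced colourings of }[1,N-K]\}.$$
This is bounded and non-increasing in $K$. For given bottom parts it converges as $n\to\infty$, and we use the same symbol for the limit. Let $\tau^*=\lim_K\tau_K^*$.

The quantity $g^p(Z_K)_p$ counts $p$-tuples of pairwise inequivalent extendable colourings. Extend each to a balanced solution. For large $n$ the resulting tuple is not $K$-degenerate: degeneracy would give $\pi\mathbf b-\mathbf b=O_K(1)$, and hence $\pi\in\Pi$. By (4.2) and Lemma 7, we may count only $K$-rich tuples, with error $o_K(1)$. The members of a rich tuple are automatically inequivalent.

For a rich tuple, let $J_{\boldsymbol\chi}=J(\mathbf y/X)$, where $\mathbf y$ is $(n,\bar{\mathbf b},\dots,\bar{\mathbf b})$ minus the contribution of the parts after the $K$-th. Put $J_{\boldsymbol\chi}=0$ for other tuples. The last $K$ parts take only finitely many values, so (4.4) applies with $\phi=e^w\prod_j1_{F_w}(\mathbf u^j)$. It gives
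$$\mathcal E[\psi\,(Z_K)_p]=C_1^p\,\mathcal J_K+o_K(1),\qquad \mathcal J_K=\mathbb E\,\mathbb E_{\boldsymbol\chi}\Big[J_{\boldsymbol\chi}\int_Ie^w\tau_K^*(w)^p\,dw\Big].\tag{4.5}$$
Here $\mathbb E_{\boldsymbol\chi}$ averages over independent uniform balanced colourings.

Next put $\varrho^*_\eta=\mathbb E_\chi\,\kappa_\eta\big((\bar\sigma(\chi)-\bar{\mathbf b})/X\big)$, where $\chi$ is a uniform balanced colouring of $[1,N]$. For fixed $\eta$ this equals, up to $o(1)$, a bounded Lipschitz function of $(a_i/X)_i$. We denote that function by $\varrho_\eta^*$ too. We claim that for small $\eta_1,\dots,\eta_p\le\eta$,
$$\mathcal E\Big[\psi\,(\tau_K^*)^p\prod_j\varrho_{\eta_j}^*\Big]=\mathcal J_K+o_K(1)+O(\epsilon_K(\eta)).\tag{4.6}$$
Here $\epsilon_K(\eta)\to0$ as $\eta\to0$, and the limiting bound for the term $o_K(1)$ does not depend on the $\eta_j$.

To see this, expand the product and split the range of each $\bar\sigma(\chi^j)$ into unit cubes. There are three kinds of tuple.

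* Degenerate tuples form a proportion $O_K(k^{-N})$ of all tuples. For fixed $\eta_j$ they contribute $o(1)$.
* Tuples that are neither degenerate nor rich contribute $o_K(1)$. This follows from (4.2) and Lemma 7, since $\int\kappa_{\eta_j}=1$ and $X^d\asymp k^N$.
* For rich tuples, (4.4) gives $\mathcal J_K$ with the argument of $J$ averaged over shifts of size $O(\eta)+o(1)$. Equicontinuity bounds the error.

This proves (4.6). The same calculation holds with $\psi$ and $\tau_K^*$ replaced by $1$. Since $\mathcal J_K$ does not involve the $\eta_j$, it shows that $\int\prod_j\varrho^*_{\eta_j}\,dP_t$ has a finite limit as the $\eta_j$ tend to zero independently. Thus $\varrho_\eta^*$ is Cauchy in $L^2(P_t)$ and bounded in every $L^p(P_t)$. It converges in every $L^p(P_t)$ to some $\varrho^*$.

Put $\Lambda=C_1\tau^*\varrho^*$. Comparing (4.5) with (4.6), we obtain
$$\mathcal E[\psi\,(Z_K)_p]=\mathcal E_\infty[\psi\Lambda^p]+o_K(1).\tag{4.7}$$

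### Step 4. Proof of Proposition 6

Let $\mathcal H^*$ be the event that a balanced solution exists. The Bonferroni inequalities and (4.7) give, for every $p$ and $\psi$,
$$\limsup\big|\mathcal E[1_{\mathcal H^*}]-\mathcal E_\infty[1-e^{-\Lambda}]\big|\le2\,\mathcal E_\infty[1-\psi]+\frac2{p!}\,\mathcal E_\infty[\psi\Lambda^p].$$
Let $\psi$ tend in measure to the indicator of $\{\varrho^*\le u\}$. Then let $p\to\infty$, and then $u\to\infty$. The right side tends to zero.

It remains to remove the balance condition. By (4.2), any single colouring is a solution with $\mathcal E$-measure $O(k^{-N})$. For small $\eta$ it also satisfies $\mathcal E[\kappa_\eta((\bar\sigma(\chi)-\bar{\mathbf b})/X)]\ll1$. These bounds do not depend on $R$. Therefore
$$\mathcal E[1_{\mathcal H\setminus\mathcal H^*}]=o_R(1),\qquad\|\varrho_\eta-\varrho_\eta^*\|_{L^1(P_t)}=o_R(1),$$
uniformly in small $\eta$. Also $|\tau_E-\tau^*|=o_R(1)$, since each omitted colouring removes at most one translate of $E_w$. Letting $R\to\infty$ proves both convergence statements.

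For positivity, let $Z$ count all balanced solutions. Lemma 7 gives $\mathcal E[Z^2]\ll1$. Step 3 with $p=1$, applied to all solutions and with $E_w$ in place of $F_w$, shows that $\mathcal E[Z]$ tends to a positive multiple of $\int e^w|E_w|\,dw\int\varrho^*dP_t$. Under the stated hypotheses this is positive for large $R$. Now apply the Cauchy–Schwarz inequality. ∎

## 5. Proof of Proposition 4(b)

We may pass to a subsequence along which $n/X\to t\in[1/\lambda,1]$. View a profile as a pair of sequences, read from the top and from the bottom.

Fix integers $D$ and $x$ with $x,x+D\ge1$. Condition on the outer $j$ cells at each end, and apply (2.2) to the walk between them. This shows that
$$L^{3/2}\,\mathbb P(\,\cdot\,;\ U_L=D,\ x+U_i>0\text{ for all }i)\longrightarrow Q^{+,x}\otimes Q^{-,x+D}\tag{5.1}$$
weakly, as measures on pairs of profiles.

The $m$-good profiles lie in a compact set. Along a further subsequence, the measures $L^{3/2}\mathbb P(\cdot\,;U_L=D,\ m\text{-good})$ therefore converge for every $m$ and $D$. By (5.1) and the proof of Lemma 5, their limits increase to $Q^+\otimes Q^-$ as $m\to\infty$. In particular, almost every pair of profiles is a limit of $m$-good profiles for some $m$. Proposition 6 and (2.3) now give the existence of $\varrho(\mathbf x,\boldsymbol\alpha)$.

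On $m$-good profiles, $\mathcal E[1_{\mathcal H}]$ is bounded. By Proposition 6 it converges along every convergent sequence of such profiles. So we may pass to the limit in its integral, by the extended continuous mapping theorem. Then let $m\to\infty$, using Lemma 5 and monotone convergence. With (2.3), this gives
$$XL^{3/2}\,\mathbb E[\theta^{-D}e^{T-n}1_{\mathcal H}]\longrightarrow t^{\theta-1}\iiint e^w\,G\Big(\frac{\tau_E(w)\,\varrho(\mathbf x,\boldsymbol\alpha)}{g\,(tC_0)^d}\Big)\,dQ_1\,dQ^-\,dw,\tag{5.2}$$
where
$$G(z)=\sum_{D\in\mathbb Z}\theta^{-D}\big(1-e^{-k^Dz}\big).$$

Since $G(kz)=\theta G(z)$, we have $G(z)\asymp z^c$. So the limit in (5.2) is $\asymp A_0(\boldsymbol\alpha)B_0(E)$, and it is finite by Lemma 5. In case (S) it is positive, by the lower bound $P(\mathbf b)\gg n^{-\delta}(\log n)^{-3/2}$ of [EFK, Theorem 1.4]. Hence $A_0(\boldsymbol\alpha)>0$. The last assertion of Proposition 6 then gives $B_0(E)>0$ whenever $|E|>0$, for every $\nu$. Finiteness of $A_0$ and $B_0$ follows.

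Unfolding the Fourier coefficients of $z^{-c}G(z)$, and using $\int_0^\infty(1-e^{-z})z^{-s-1}dz=-\Gamma(-s)$, gives
$$G(z)=-\frac1{\log k}\sum_r\Gamma(-s_r)\,z^{s_r}.$$
Insert this in (5.2) and use (3.1). We have $L\sim\theta\log n$, $tC_0\sim n\lambda^{-L}$ and
$$(e/\theta)^LX^{-1}t^{\theta-1}(tC_0)^{-dc}\sim C_0^{-\theta}n^{-\delta}.$$
The stated formula follows. This proves Proposition 4, and hence Theorem 1. ∎

## 6. Oscillation

Now let $k=2$, so that $\lambda=2$ and $2^{s_r}=\theta$. The Gamma function has no zeros, and the Fourier coefficients of $f_\alpha$ are continuous in $\alpha$. Also $\log_2n$ is dense modulo $1$. By (1.1), Theorem 2 therefore follows from the next two propositions.

**Proposition 8.** *In each of (F), (S) and (H), we have $B_r\ne0$ for some $r\ne0$.*

**Proposition 9.** *For every $r$, there are arbitrarily small $\alpha$ with $A_r(\alpha)\ne0$.*

### 6.1 The small parts: proof of Proposition 8

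The idea is that subset sums are almost all distinct too often for the law of $\tau$ to have a bounded density.

The numbers $B_r$ are the Fourier coefficients of a finite positive measure on $\mathbb R/\mathbb Z$. Keep only the term $u=1$ of (2.4), or the single term in case (S). Its non-empty slices all equal $\{0\}$, or all equal $(0,\log2]$. Let $\tau_0$ be the measure of this slice, and let $\tau\le\tau_0$ be the corresponding statistic. Our measure dominates the image of $\tau^cQ^-$ under $\log_2\tau$. If $B_r=0$ for all $r\ne0$, the measure is uniform, and so
$$Q^-\big(\tau\ge(1-\varepsilon)\tau_0\big)\ll\varepsilon\qquad(0<\varepsilon<\tfrac12).\tag{6.1}$$

Choose an integer $u_0$ such that $a(u+1.1)\ge2a(u)\ge2$ for $u\ge u_0$. Put $u_1=u_0+4j$. Require that there be no points in $(0,u_0]$, and exactly $j$ points in $(u_0,u_1]$, with gaps at least $1.1$. This has Poisson probability at least
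$$e^{-u_1}(2.9j)^j/j!\gg j^{-1/2}(2.9e^{-3})^j.$$
On this event, the sums of distinct subsets of $z_1,\dots,z_j$ differ by at least $1$.

Let the $i$-th point after $u_1$ lie in the $l_i$-th cell after $u_1$. Require also that $\sum_i2^{i-l_i}\le C_2$. By (4.1) and Section 5, this set of profiles has positive $Q^-$-measure if $C_2$ is large. By (R), the measures of our two requirements multiply.

Say that two distinct subsets of $\{1,\dots,K\}$ *collide* if their sums differ by less than $1$. At stage $K$ of the definition of $\tau$, the loss relative to $\tau_0$ is at most $2^{-K}$ times the number of colliding pairs. No pair whose largest differing index is at most $j$ collides. At most $2^{K+j+i}$ pairs have largest differing index $j+i$. Given the profile and $z_1,\dots,z_j$, each of them collides with probability $O(2^{-u_1-l_i})$.

So the conditional mean of $1-\tau/\tau_0$ is $O(2^{j-u_1})=O(8^{-j})$. By Markov's inequality there is a constant $C_3$ with
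$$Q^-\big(\tau\ge(1-C_38^{-j})\tau_0\big)\gg j^{-1/2}(2.9e^{-3})^j.$$
Since $8\cdot2.9>e^3$, this contradicts (6.1) for large $j$. ∎

### 6.2 The large parts: preliminary estimates

Write $Q=Q^+$. Let the *depth* $\Delta$ be the least positive integer $x$ such that $x+U>0$ forever. By construction, $Q(\Delta\le j)=j$.

Let $\widetilde Q$ be the product of $Q$ with the unnormalized Poisson measure $\sum_p\frac1{p!}(\theta\,dx/x)^{\otimes p}$ on finite sets of parts in $(1,\infty)$. By (R) and (2.3),
$$\widetilde Q=v^\theta\,\mathrm{dil}_v\widetilde Q\quad(v>0),\qquad\widetilde Q=\int_0^\infty u^{\theta-1}\,\mathrm{dil}_uQ_1\,du.\tag{6.2}$$

Let $\varrho_{\mathbf x}(u)$ be the pointwise limit of $\int\kappa_\eta(y-u)\,d\mu_{\mathbf x}(y)$. It exists for almost every $u$, by Lebesgue differentiation. By Fubini's theorem and (6.2), for each fixed $u>0$ it exists for $\widetilde Q$-almost every $\mathbf x$. For almost every $\alpha$, it agrees $Q_1$-almost everywhere with the limit in measure that defines $A_r(\alpha)$.

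**Lemma 10.** *The measure $\mu_{\mathbf x}$ is absolutely continuous for $Q$-almost every $\mathbf x$. For each $A\ge0$ the following hold.*

*(i) $Q[\|\varrho_{\mathbf x}\|_2^2;\Delta\le j]\ll j2^j$.*

*(ii) If $\phi(x)=1+O(x)$ on $(0,1]$, then*
$$Q\Big[\prod_i\phi(x_i);\Delta\le j\Big]=j\exp\Big(\theta\int_0^1(\phi(x)-1)\frac{dx}x\Big)+O_\phi(1).$$
*In particular, $Q[e^{AT};\Delta=j]\ll_A1$.*

*(iii) $Q[e^{AT}|\mathrm{supp}\,\mu_{\mathbf x}|^{1-c};\Delta=j]\ll_A2^{-(1-c)j}$.*

*(iv) $Q[e^{AT}\varrho_{\mathbf x}(u)^c]\ll_A1$, uniformly for $u\ge1$.*

*Proof.* (i) Condition on the profile, and let $x_i$ lie in cell $j(i)$. Two independent random subsets first differ at index $i$ with probability $2^{-i}$. In that case their sums are within $\eta$ of each other with probability $O(\eta2^{j(i)})$. Moreover $\sum_i2^{j(i)-i}\ll\sum_{l\ge0}2^{-U(l)}$, and by (2.2),
$$\sum_lQ[2^{-U(l)};\Delta\le j]=\sum_{l,y}\mathsf K_l(j,y)\,y\,2^{j-y}\ll j2^j .$$
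Divide by $\eta$ and apply Fatou's lemma. This gives an $L^2$ density with the stated bound.

(ii) Expand $\prod_i(1+(\phi(x_i)-1))$ and apply Mecke's formula. Adding $p$ points lowers the depth by an amount between $0$ and $p$. So the $Q$-measure of the event that the enlarged configuration has depth at most $j$ lies in $[j,j+p]$. Sum over $p$.

(iii) Suppose $\Delta=j$, and stop at the first integer $l$ with $U(l)=1-j$. There are $l+1-j$ parts above $2^{-l}$. The remaining parts are $2^{-l}\mathbf y$, where $\mathbf y$ has depth $1$. So $|\mathrm{supp}\,\mu_{\mathbf x}|\le2^{1-j}T(\mathbf y)$. By (R) and (ii), $Q[|\mathrm{supp}\,\mu_{\mathbf x}|;\Delta=j]\ll2^{-j}$. Now use Hölder's inequality and (ii).

(iv) For $v\in[\frac12,1]$ we have $Q\ge v^\theta\mathrm{dil}_vQ$. Hence $Q[e^{AT}\varrho_{\mathbf x}(u)^c]\ll Q[e^{2AT}\varrho_{\mathbf x}(vu)^c]$. Integrate over $v$, use $\int\varrho_{\mathbf x}^c\le|\mathrm{supp}\,\mu_{\mathbf x}|^{1-c}$, and apply (iii). ∎

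### 6.3 A Laplace transform

Fix $s=s_r$. By Lemma 10(iv), the function
$$\Psi(\xi)=Q[\varrho_{\mathbf x}(1)^se^{\xi T}]$$
is entire. Put $\mathcal I(\xi)=\int_0^1(e^{\xi x}-1)\,dx/x$.

For large $\xi$, the weight $e^{\xi T}$ produces so many parts that $\varrho_{\mathbf x}(1)$ is essentially a product over them. The mean of such a product over a Poisson process is an exponential, and so cannot vanish. The next lemma makes this precise.

**Lemma 11.** *For all large real $\xi$, we have $\Psi(\xi)\ne0$ and $|\Psi(\xi)|\le\xi^{O(1)}e^{c\xi+\mathcal I(\xi)}$.*

*Proof.* **Tilting.** By (R), split $\mathbf x$ into a Poisson process $\mathbf v$ on $(1/\xi,1]$ and a configuration $\mathbf y/\xi$, where $\mathbf y$ has law $Q$. In this proof $T$ means $T(\mathbf y)$.

Select each part $x$ independently with probability $1/(1+e^{\xi x})$. Let $\tilde\varrho$ be the density at $1$ of the sum of the selected parts. Then
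$$\varrho_{\mathbf x}(1)=e^\xi\,\tilde\varrho\,\prod_{x\in\mathbf x}\frac{1+e^{-\xi x}}2,\qquad\tilde\varrho=\sum_{S\subset\mathbf v}\pi(S)\,f(1-\Sigma S).$$
Here $\pi(S)$ is the probability of selecting exactly $S$ from $\mathbf v$, and $\Sigma S$ is its sum. The function $f$ is the density of the selected sum from $\mathbf y/\xi$. It is supported in $[0,T/\xi]$ and satisfies
$$f(z)\le\xi e^{T-\xi z}\varrho_{\mathbf y}(\xi z).\tag{6.3}$$

Put $\phi(y)=e^y\big((1+e^{-y})/2\big)^s$ and $F=\prod_{y\in\mathbf y}\phi(y)$, so that $|F|\le e^T$. Absorb the factors $|\phi(\xi x)|$, $x\in\mathbf v$, into the intensity of $\mathbf v$. The new intensity is $e^{\xi x}(1+e^{-\xi x})^c\,dx/x$; write $\mathbb E$ for the corresponding expectation. Since $2^s=\theta$,
$$\Psi(\xi)=e^{s\xi}\,\mathcal Z\,Q\big[F\,\mathbb E(\Theta\,\tilde\varrho^{\,s})\big],\tag{6.4}$$
where
$$\Theta=\prod_{x\in\mathbf v}(1+e^{-\xi x})^{i\operatorname{Im}s},\qquad\mathcal Z=\exp\int_1^\xi\big(e^y(1+e^{-y})^c-\theta\big)\frac{dy}y=\xi^{O(1)}e^{\mathcal I(\xi)}.$$
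We have $1-\cos(\operatorname{Im}s\cdot\log(1+e^{-y}))\ll e^{-2y}$. The exponential formula for Poisson processes therefore gives
$$|\mathbb E\Theta|\gg1.\tag{6.5}$$

**Moments of $\tilde\varrho$.** For $l=1,2$, let $S_l$ be the sum of a Poisson process of intensity $k_l(x)\,dx/x$, where
$$k_l(x)=(1+e^{-\xi x})^{c-l}\,1_{(1/\xi,1]}(x).$$
Let $S_0$ correspond to the intensity $e^{-\xi x}k_2(x)\,dx/x$, and let $S_2'$ be a copy of $S_2$. Take all of these independent. The marking theorem gives
$$\mathbb E\tilde\varrho=\mathbb Ef(1-S_1),\qquad\mathbb E\tilde\varrho^{\,2}=\mathbb E\big[f(1-S_0-S_2)\,f(1-S_0-S_2')\big].\tag{6.6}$$

For $l=1,2$, the variable $S_l$ has an atom of mass $\asymp1/\xi$ at $0$. Elsewhere it has a density $p_l$, supported in $[1/\xi,\infty)$. Mecke's formula gives $zp_l(z)=\mathbb Ek_l(z-S_l)$.

For $1/\xi\le z\le1$, the probability of having no point in $[z,1]$ is $O(z)$. It follows that $p_l\ll1$. Also $S_l$ converges in law to the Dickman distribution, which is continuous and gives mass $e^{-\gamma}$ to $[0,1]$; here $\gamma$ is Euler's constant. Hence $p_l(z)\to e^{-\gamma}$ as $\xi\to\infty$ and $z\to1$.

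The law of $S_0$ is that of $S_2$ tilted by $e^{-\xi z}$. Away from $0$ it therefore has density $O(\xi e^{-\xi z})$.

**Large depth.** By (6.3), the term $S=\emptyset$ of $\tilde\varrho$ is $O(e^T\varrho_{\mathbf y}(\xi))$. We have $|u^s-v^s|\ll|u-v|^c$ for $u,v\ge0$. So by Lemma 10(iv), deleting this term changes the $Q$-integral in (6.4) by $O(1)$. Call the remaining sum $\tilde\varrho_1$. Then $\mathbb E\tilde\varrho_1=(f*p_1)(1)\ll1$.

The intensity of $\mathbf v$ is at most $2e^{\xi x}dx/x$. So the mean measure of its non-empty subset sums has density $O(\xi^3e^\xi)$ on $[0,1]$. This gives $\mathbb P(\tilde\varrho_1>0)\ll\xi^3e^\xi|\mathrm{supp}\,\mu_{\mathbf y}|$. By Hölder's inequality and Lemma 10(ii) and (iii),
$$Q[e^T\,\mathbb E\tilde\varrho_1^{\,c};\Delta=j]\ll\min\big(1,(\xi^3e^\xi2^{-j})^{1-c}\big).$$
Put $j_1=\lfloor\theta\xi-\xi^{2/3}\rfloor$. Since $2^{\theta\xi}=e^\xi$, the depths exceeding $j_1$ contribute $O(\xi^{2/3})$ in total.

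**Small depth.** Within $\{\Delta\le j_1\}$, discard those $\mathbf y$ with $T>\sqrt\xi$ or $\|\varrho_{\mathbf y}\|_2^2>\xi2^{j_1}$. By Lemma 10(i) and (ii), they have $Q$-measure $O(1)$. By Cauchy–Schwarz, the integral of $e^T$ over them is $O(\sqrt\xi)$.

For the remaining $\mathbf y$, the density $f$ is supported in $[0,\xi^{-1/2}]$. Hence $\tilde\varrho_1=\tilde\varrho$, and $\mathbb E\tilde\varrho\to e^{-\gamma}$ uniformly. By (6.6),
$$\mathbb E\tilde\varrho^{\,2}=\mathbb E\Big[\big(\mathbb P(S_2=0)\,f(1-S_0)+(f*p_2)(1-S_0)\big)^2\Big].$$
The second summand is bounded and tends to $e^{-\gamma}$ in probability. For the first, (6.3) gives
$$\mathbb Ef(1-S_0)^2\ll\xi e^{-\xi+\sqrt\xi}\,\|f\|_2^2\ll\xi^3e^{3\sqrt\xi}\,2^{-\xi^{2/3}}\to0.$$
So $\tilde\varrho\to e^{-\gamma}$ in $L^2$, uniformly in these $\mathbf y$.

Combining these estimates with Lemma 10(ii), we find
$$Q\big[F\,\mathbb E(\Theta\,\tilde\varrho^{\,s})\big]=\theta\xi\left(e^{-\gamma s}\,\mathbb E\Theta\cdot\exp\Big(\theta\int_0^1(\phi(y)-1)\frac{dy}y\Big)+o(1)\right).$$
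By (6.5) this has modulus $\asymp\xi$. The lemma follows from (6.4). ∎

### 6.4 Proof of Proposition 9

For $\xi<0$ we compute $\widetilde Q[\varrho_{\mathbf x}(1)^se^{\xi T}]$ in two ways. One uses (6.2). The other uses the fact that each part larger than $1$ halves $\varrho_{\mathbf x}(1)$, together with $\theta2^{-s}=1$. The result is
$$\Phi(\xi):=\int_1^\infty u^{\theta-1-s}A_r(1/u)\,e^{\xi u}\,du=\exp\Big(\int_1^\infty e^{\xi x}\frac{dx}x\Big)\Psi(\xi)=\frac{e^{-\gamma-\mathcal I(\xi)}}{-\xi}\,\Psi(\xi).\tag{6.7}$$
The case $r=0$ justifies absolute convergence.

Suppose that $A_r(\alpha)=0$ for all small $\alpha$. Then $\Phi$ is entire of exponential type, and the two outer expressions in (6.7) also agree for $\xi>0$.

The function $e^{-\xi}\Phi(\xi)$ is bounded on $\operatorname{Re}\xi\le0$. By Lemma 11 it tends to zero along the positive real axis, because $c<1$. The Phragmén–Lindelöf principle, applied in the two remaining quadrants, shows that it is bounded on $\mathbb C$. It is therefore identically zero. This contradicts the non-vanishing in Lemma 11.

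Proposition 9 and Theorem 2 are proved. ∎

## 7. Proof of Corollary 3

**(a)** Both sequences have shape $(\frac12,\frac12)$, with $g=2$ and $g=1$ respectively. Apply Theorem 1, noting that $f_{1/2}$ has period $1$ and $2^{-c}=\log2$.

**(b)** Put $\beta=b^{-\delta}(\log b)^{-3/2}$. By [M] and [EFG], $P(b,n-b)\asymp\beta$ uniformly for $2\le b\le n/2$.

Let $\mathsf s_T$ be the proportion of polynomials or permutations of size $T$ that have a factor of size $b$ and no prime factor or cycle larger than $b$. Let $\mathsf r_l$ be the proportion of those of size $l$ whose prime factors or cycles are all larger than $b$. Then
$$P(b,n-b)=\sum_T\mathsf s_T\,\mathsf r_{n-T}.$$
We have $\mathsf r_0=1$. Standard sieve estimates (see [W]) give $\mathsf r_l\ll1/b$ for $l\ge1$, and $b\,\mathsf r_l\to e^{-\gamma}$ when $b\to\infty$ and $l/b\to\infty$.

The order-of-magnitude bound gives $\sum_{T\le8b}\mathsf s_T\ll b\beta$, and $\mathsf s_T\ll\beta$ for $T\ge2b$. Removing one cycle or prime power from the complementary factor of size $T-b$ gives
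$$(T-b)\,\mathsf s_T\le\sum_{j\le b}\mathsf s_{T-j}+O\Big(\sum_{j>b}2^{-j/2}\mathsf s_{T-j}\Big).$$
The last term accounts for proper prime powers in (F). Applying this inequality twice shows that $\mathsf s_T\ll(b/T)^2\beta$ for $T\ge8b$. Therefore
$$P(b,n-b)=\frac{e^{-\gamma}}b\sum_T\mathsf s_T+o(\beta)\qquad(b\to\infty,\ n/b\to\infty).$$

The main term does not depend on $n$. For $n=2^jb$ with $j\ge2$ fixed, Theorem 1 gives $P(b,n-b)/\beta=2^{-j\delta}f_{2^{-j}}(\log_2b)+o(1)$. Since $\log_2b$ is dense modulo $1$, the functions $2^{-j\delta}f_{2^{-j}}$ are uniformly Cauchy. Their limit $f_0$ gives the stated asymptotic. It is positive by the order-of-magnitude bound.

**(c)** A permutation counted by $P(n/k,\dots,n/k)$ lies in a transitive wreath product. Conversely, we use three estimates from [EFK, Theorems 1.2 and 1.3, (1.1) and Lemma 2.1(c)]. Write $\delta_j$ for the value of $\delta$ in dimension $j$; it increases with $j$, and $\delta_3<\frac12$.

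* The proportion of permutations that permute some $k$ equal blocks non-trivially is $O(n^{-1/2})$.
* For each $j\mid n$ with $k<j<n$, the proportion preserving a partition into $j$ equal blocks is $O(n^{-\min(\delta_{k+1},1/2)})$.
* The proportion lying in a primitive subgroup other than $S_n$ or $A_n$ is at most $n^{-1+o(1)}$.

Since $n$ has $n^{o(1)}$ divisors, all these contributions are negligible. ∎
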